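\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sft}{\mathsf{t}}
\newcommand{\sfV}{\mathsf{V}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Mbar}{\overline{M}}

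\title{Gopakumar-Vafa invariants of nodal rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, in every degree, the contribution of a nodal union of rational curves in a Calabi-Yau 3-fold to genus zero Gromov-Witten invariants. The only hypothesis is a first order rigidity condition, which holds for very general normal data. The answer depends only on the dual graph, and it is the classical limit of an explicit sum of Schur functions. Bryan, Katz and Leung treated curves with one node and left the case of more nodes open.

We verify the hypothesis for the six-nodal plane curves on a very general quintic 3-fold, and so determine their contributions to all of its instanton numbers. For star-shaped graphs the invariants are Euler characteristics of character varieties. The same numbers give the Gopakumar-Vafa type invariants of families of nodal curves in CY 4-folds.
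\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The genus zero Gopakumar-Vafa invariants of a Calabi-Yau 3-fold $Y$ are defined from its Gromov-Witten invariants by
\begin{align}\label{intro:AM}
\GW_{\beta}=\sum_{k|\beta}\frac{1}{k^3}\, n_{\beta/k}.
\end{align}
The factor $1/k^3$ is the contribution of the $k$-fold covers of an embedded $\bP^1$ with normal bundle $\oO(-1)^{\oplus 2}$ \cite{AM}. If all rational curves in $Y$ were of this kind and pairwise disjoint, then $n_\beta$ would be their number. The same ideal picture underlies Katz's sheaf-theoretic definition of $n_\beta$ \cite{Katz}. On CY 4-folds it underlies the invariants of Klemm-Pandharipande \cite{KP} and the conjectures of Cao-Maulik-Toda \cite{CMT}; see \cite{KT} for recent work in that setting.

The ideal picture already fails for a general quintic 3-fold. By Vainsencher \cite{Vai}, it contains $17{,}601{,}000$ rational plane quintics, each with six nodes. A stable map to a nodal curve can pass from one branch to the other at a node, and such maps are not accounted for by (\ref{intro:AM}). To know what $n_\beta$ counts, one needs a multiple cover formula for nodal curves.

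Pandharipande found the extra term for double covers (see \cite[Chapter 9]{CK}). Bryan-Katz-Leung \cite{BKL} proved that a sufficiently rigid rational curve with one node contributes $1$ to the GV invariant in every degree. They point out that their method does not extend to more nodes, and that they have no conjectural formula for that case. This paper gives the formula for any number of nodes and components.

\subsection{The multiple cover formula}
Let $Z\subset Y$ be a connected proper nodal curve whose components $C_v$ are rational. Let $\Gamma$ be its dual graph, and let $k_v$ be the valence of the vertex $v$, with loops counted twice. We write
\begin{align*}
\sfs_{\lambda/\eta}=s_{\lambda/\eta}(1,q,q^2,\ldots)\in\bQ(q), \qquad \sfs_\lambda=\sfs_{\lambda/\emptyset}
\end{align*}
for the principal specializations of skew Schur functions. Summing over all assignments of a partition $\lambda_v$ to each vertex, we set
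\begin{align}\label{intro:Z}
\zZ_\Gamma=\sum_{(\lambda_v)}\ \prod_{v}\sfs_{\lambda_v}^{\,2-k_v}\,Q_v^{|\lambda_v|}
\prod_{\text{edges } vw}\Big(\sum_{\eta}\sfs_{\lambda_v/\eta}\,\sfs_{\lambda_w/\eta}\Big).
\end{align}
For nonzero effective cycles $\gamma=\sum\gamma_v C_v$, define numbers $N_\gamma(\Gamma)$ and $n_\gamma(\Gamma)$ by
\begin{align}\label{intro:N}
\sum_{\gamma}N_\gamma(\Gamma)Q^\gamma=\lim_{q\to1}\,(1-q)^2\log\zZ_\Gamma,
\qquad
N_\gamma(\Gamma)=\sum_{k|\gamma}\frac{1}{k^3}\,n_{\gamma/k}(\Gamma).
\end{align}
We will show that the limit exists.

Some genericity assumption on $Z$ is needed, even when $Z$ is smooth. Ours is called \emph{rigidity} (Definition~\ref{def:rigid}). It involves only the first order neighbourhood of $Z$, and for smooth $Z$ it says that the normal bundle is $\oO(-1)^{\oplus2}$. In each degree it is a Zariski open condition, and it is non-empty for every $Z$ (Corollary~\ref{cor:general}).

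\begin{thm}\emph{(Theorem \ref{thm:main})}\label{intro:main}
Suppose that $Z$ is rigid in degree $\gamma$. Then the genus zero stable maps onto the cycle $\gamma$ form an open and closed subset of the moduli space of stable maps to $Y$, and their contribution to the GW invariant is $N_\gamma(\Gamma)$.
\end{thm}

For an irreducible curve with $g$ nodes, we write $N_d(g)$ and $n_d(g)$ for these numbers. The formula then reads
\begin{align}\label{intro:irr}
\sum_{d\geqslant1}N_d(g)Q^d=\lim_{q\to1}\,(1-q)^2\log\sum_{\lambda}\sfs_\lambda^{\,2-2g}\Big(\sum_\eta\sfs_{\lambda/\eta}^{\,2}\Big)^{g}Q^{|\lambda|}.
\end{align}

\subsection{Applications I: the quintic}
Vainsencher's curves are complete intersections, so their normal bundles are special. We prove that they are nevertheless rigid in all degrees. The following result therefore does not depend on Clemens' conjecture.

\begin{thm}\emph{(Theorem \ref{thm:quintic}, Proposition \ref{prop:values})}
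On a very general quintic 3-fold, every irreducible six-nodal plane quintic contributes exactly $n_d(6)$ to the instanton number of degree $5d$, for all $d\geqslant1$. The first values are
\begin{align*}
1,\quad 6,\quad 66,\quad 946,\quad 15961,\quad 298518 .
\end{align*}
\end{thm}

\subsection{Applications II: character varieties and growth}
For star-shaped graphs the invariants have a topological meaning.

\begin{prop}\emph{(Proposition \ref{prop:star})}
If $\Gamma$ is a star-shaped tree with $k$ legs and $\gamma$ contains the central curve, then $n_\gamma(\Gamma)$ is the Euler characteristic of a generic character variety of the $k$-punctured sphere.
\end{prop}

For irreducible curves the invariants are finite, tame or wild according to the number of nodes.

\begin{prop}\emph{(Proposition \ref{prop:growth})}
We have $n_d(0)=0$ for $d\geqslant2$, and $n_d(1)=1$ for all $d$. For $g\geqslant2$, the numbers $n_d(g)$ are positive integers and grow at least exponentially in $d$.
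\end{prop}

\subsection{Applications III: CY 4-folds}
On a CY 4-fold rational curves move, so the analogue of $Z$ is a surface $S=\bigcup S_v$ fibred in nodal curves.

\begin{thm}\emph{(Corollary \ref{cor:CY4})}
Let $S$ be a surface in a projective CY 4-fold $X$, fibred equisingularly in rigid nodal curves with dual graph $\Gamma$. Its contribution to the Klemm-Pandharipande invariant of class $\gamma$ with insertion $\alpha\in H^4(X)$ is
\begin{align*}
n_\gamma(\Gamma)\cdot\sum_v\gamma_v\int_{S_v}\alpha .
\end{align*}
\end{thm}

\subsection{The method and earlier work}
The argument of \cite{BKL}, following Bryan-Leung \cite{BL}, lifts stable maps to the universal cover of $Z$. For one node this cover is a chain, and its finite pieces can be contracted and then deformed by simultaneous resolution. For two or more nodes the cover contains trees that are not of ADE type, and there is no contraction to use. Toda \cite{Toda} gave a similar reduction to trees for DT invariants. Karp-Liu-Mari\~no \cite{KLM} computed the invariants of certain formal toric configurations by the topological vertex \cite{AKMV}.

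We use instead the deformation of $Y$ to the normal cone of $Z$. After one blow-up it becomes semistable. Its special fibre has one local curve for each vertex of $\Gamma$ and one conic bundle for each edge. Rigidity makes the moduli space of maps to the special fibre compact, so that we can localize with respect to a torus which does not act on $Y$.

The local curves are handled by the TQFT method of Bryan-Pandharipande \cite{BP1, BP2}, and we derive the genus zero part that we need. The edge factor in (\ref{intro:Z}) is a form of the two-leg vertex of \cite{AKMV}. A relation between GV theory and parabolic character varieties was proposed, for local orbifold curves, by Chuang-Diaconescu-Donagi-Pantev \cite{CDDP}.

\subsection{Speculation for general graphs}
Bezrukavnikov-Kapranov \cite{BeK} describe multiplicative quiver varieties by microlocal sheaves on nodal curves. In view of Proposition~\ref{prop:star}, we expect $n_\gamma(\Gamma)$ to be the Euler characteristic of the generic multiplicative quiver variety of $(\Gamma,\gamma)$ for every $\Gamma$. We do not prove this, and we make no claim about higher genus.

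\subsection{Notation and convention}
We work over $\bC$. A CY $n$-fold is a smooth quasi-projective $n$-fold with trivial canonical bundle. Stable maps have connected domains of genus zero. Contact points of relative stable maps are unordered. For symmetric functions we follow \cite{Mac}. In particular $p_\mu$ denotes a product of power sums, $\ell(\mu)$ is the number of parts of $\mu$, and the Hall pairing satisfies $\langle s_\lambda,s_\mu\rangle=\delta_{\lambda\mu}$ and $\langle p_d,p_d\rangle=d$.

\section{Definitions and rigidity}

\subsection{Normal data}
Let $Z$ be a connected proper nodal curve with rational components, and let $\nu\colon\widetilde Z=\coprod\widetilde C_v\to Z$ be its normalization. A \emph{normal datum} $(N,\theta)$ on $Z$ consists of a rank two bundle $N$ with $\det N\cong\omega_Z$ and, for each node $p$, a nonzero linear form $\theta_p$ on $N|_p$ given up to a scalar. Note that $N$ has degree $k_v-2$ on $\widetilde C_v$.

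An embedding of $Z$ in a CY 3-fold $Y$ gives a normal datum with $N=N_{Z/Y}$. Near a node there are analytic coordinates in which $I_Z=(xy,t)$, and we take $\theta_p$ to be the class of $xy$. It spans the kernel of $N^\vee|_p\to\Omega_Y|_p$, so it does not depend on the coordinates.

Let $u\colon C\to Z$ be a non-constant stable map. A \emph{cluster} over the node $p$ is a connected component $K$ of $u^{-1}(p)$. Near $K$ the map $u$ has a degree over each of the two branches of $Z$ at $p$. We call $K$ \emph{balanced} if the two degrees are equal. Any $\sigma\in H^0(C,u^*N)$ takes a constant value $\sigma(K)\in N|_p$ on $K$.

\begin{defi}\label{def:rigid}
A section $\sigma\in H^0(C,u^*N)$ is \emph{admissible} if $\theta_p(\sigma(K))=0$ for every node $p$ and every unbalanced cluster $K$ over $p$. The normal datum is \emph{rigid in degree $\gamma$} if no stable map with $u_*[C]=\gamma$ has a nonzero admissible section. It is \emph{rigid} if it is rigid in every degree.
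\end{defi}

For $\gamma=C_v$, the admissible sections are the sections of the normal bundle of the immersion $\widetilde C_v\to Y$. So rigidity in that degree says that this bundle is $\oO(-1)^{\oplus 2}$.

\subsection{Local GW invariants}
Let $\Mbar_0(Z,\gamma)\subset\Mbar_0(Y)$ be the compact set of stable maps with cycle $\gamma$.

\begin{lem}\label{lem:isolated}
If $Z\subset Y$ is rigid in degree $\gamma$, then $\Mbar_0(Z,\gamma)$ is open in $\Mbar_0(Y)$.
\end{lem}
\begin{proof}
Suppose not. Then there is a family of stable maps $u\colon\cC\to Y$, over a disc with coordinate $s$, such that $u_0\in\Mbar_0(Z,\gamma)$ but $u$ does not factor through $Z$. Let $m\geqslant1$ be the largest integer such that $s^m$ divides $u^*h$ for all local sections $h$ of $I_Z$. Then
\begin{align*}
h\mapsto (s^{-m}u^*h)|_{s=0}
\end{align*}
is a nonzero section $\sigma$ of $u_0^*N$. We show that it is admissible, which is a contradiction.

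Let $K$ be a cluster with $\theta_p(\sigma(K))\neq0$. Near $K$ we have $u^*(xy)=s^m\cdot(\text{unit})$. Take a small neighbourhood of $K$ in $\cC$ whose fibres are bordered curves, with one boundary circle for each non-contracted branch at $K$. For $s\neq0$ the function $u^*x$ has no zeros on the fibre, so its winding numbers along these circles sum to zero. A branch covering the $x$-axis with degree $d$ contributes $d$. A branch covering the $y$-axis with degree $d$ contributes $-d$. Hence $K$ is balanced.
\end{proof}

In this situation we give $\Mbar_0(Z,\gamma)$ the structure of an open substack of $\Mbar_0(Y)$, and define $\GW_\gamma(Z)\in\bQ$ to be the degree of its virtual class.

\subsection{Very general normal data are rigid}

\begin{lem}\label{lem:open}
In an algebraic family of normal data on an equisingular family of nodal curves, rigidity in degree $\gamma$ is a Zariski open condition.
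\end{lem}
\begin{proof}
The pairs $(u,[\sigma])$, with $u$ of degree $\gamma$ and $[\sigma]$ a line in $H^0(u^*N)$, form a stack which is proper over the base. Admissibility is a constructible condition on it, so it suffices to show that it passes to limits.

Let $(u_i,\sigma_i)$ be admissible and converge to $(u,\sigma)$. Let $K$ be a cluster of $u$ with $\theta_p(\sigma(K))\neq0$. For large $i$, all clusters of $u_i$ near $K$ satisfy the same inequality, so they are balanced. Their degrees over either branch add up to the degree of $K$. Hence $K$ is balanced.
\end{proof}

The next example is modelled on a curve in one fibre of a family of K3 surfaces, with the $c_v$ in the role of the derivatives of the periods.

\begin{prop}\label{prop:model}
Suppose that there is an exact sequence
\begin{align*}
0\to\omega_Z\to N\to\oO_Z\to0
\end{align*}
such that no $\theta_p$ vanishes on $\omega_Z|_p$. The kernel of $\theta\colon N\to\bigoplus_p\bC_p$ is then an extension of $\oO_Z$ by $\nu_*\omega_{\widetilde Z}$. Let
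\begin{align*}
(c_v)\in H^1(\widetilde Z,\omega_{\widetilde Z})=\bigoplus_v\bC
\end{align*}
be its class. If $\sum c_v\gamma_v\neq0$, then $(N,\theta)$ is rigid in degree $\gamma$.
\end{prop}
\begin{proof}
The class $(c_v)$ determines $(N,\theta)$ by push-out. So, up to an overall sign of the $c_v$, we have the following description. Fix a smooth point $z_v$ of $Z$ on each $C_v$. A local section of $N$ is a pair $(\xi,t)$, where $t$ is a function and $\xi$ is a section of $\omega_Z(\sum z_v)$ with residue $c_vt(z_v)$ at $z_v$. The form $\theta_p$ is the residue of $\xi$ along one of the branches at $p$.

Let $\sigma$ be an admissible section for $u\colon C\to Z$. Its image $t\in H^0(\oO_C)$ is a constant. On each non-contracted component of $C$, pulling back forms turns $\sigma$ into a meromorphic 1-form $\xi$. It has at most simple poles, and they lie over the $z_v$ or over the nodes. The residues over $z_v$ add up to $c_v\gamma_vt$. The residues at a cluster $K$ with degrees $d',d''$ add up to
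\begin{align*}
(d'-d'')\,\theta_p(\sigma(K))=0 .
\end{align*}
The residue theorem gives $t\sum c_v\gamma_v=0$, so $t=0$.

Now $\xi$ has poles only at clusters. Form the graph whose vertices are the non-contracted components and the clusters, and whose edges are the poles of $\xi$. It is a forest, since $C$ has genus zero. It has no vertex of valence one, since the residues at each vertex sum to zero. So it has no edges. Hence $\xi$ is holomorphic on each $\bP^1$, and therefore zero. Thus $\sigma$ vanishes on the non-contracted components. It is constant on the others, so $\sigma=0$.
\end{proof}

\begin{cor}\label{cor:general}
On any $Z$, a very general normal datum is rigid.
\end{cor}
\begin{proof}
For $L$ sufficiently ample, any two given bundles with determinant $\omega_Z$ are extensions of $\omega_Z\otimes L$ by $L^{-1}$. So any two normal data lie in a common irreducible family. Apply Lemma~\ref{lem:open}, and Proposition~\ref{prop:model} with all $c_v=1$.
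\end{proof}

\section{Degeneration to the normal cone}\label{sec:deg}
In this section $Z\subset Y$ has at least one node and is rigid in degree $\gamma$.

\subsection{The semistable family}
Let
\begin{align*}
\nN=\mathrm{Spec}_Y\,\oO_Y[s,\ s^{-2}I_Z]\longrightarrow\bA^1_s .
\end{align*}
This is the deformation to the normal cone, after a base change of degree two. Its fibre over $s\neq0$ is $Y$, and its fibre over $0$ is $\Tot_Z(N)$. Near a node $p$ of $Z$, it is the hypersurface
\begin{align*}
xy=s^2w
\end{align*}
in the coordinates $(x,y,w,\tau,s)$, where $\tau=t/s^2$. The functions $w$ and $\tau$ restrict to linear coordinates on the plane $N|_p=\{x=y=s=0\}$, and $w$ restricts to $\theta_p$.

Let $\yY\to\nN$ be the blow-up of these planes. The exceptional divisor over $N|_p$ is the conic bundle
\begin{align*}
P_p=\{X'X''=wS^2\}\subset\bP^2\times N|_p,\qquad (X':X'':S)=(x:y:s).
\end{align*}
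On the chart $S\neq0$, the functions $(x/s,y/s,\tau,s)$ are coordinates on $\yY$. On the chart $X'\neq0$, the functions $(x,s/x,w,\tau)$ are coordinates, and $s$ is the product of the first two. The third chart is similar. So $\yY$ is smooth, and its special fibre is the reduced normal crossing divisor
\begin{align}\label{fibre}
\yY_0=\Big(\coprod_v\Tot(N|_{\widetilde C_v})\Big)\cup_D\Big(\coprod_pP_p\Big).
\end{align}
The smooth divisor $D$ consists of two copies of $N|_p$ for each node. In $P_p$ these are the two sections given by $S=0$. In $\Tot(N|_{\widetilde C_v})$ they are the fibres over the preimages of the nodes.

\subsection{Compactness}
We use J.~Li's stack of stable maps to expansions of $\yY/\bA^1$ \cite{Li1, Li2}; see also \cite{AF}. Composing with $\yY\to Y$ and stabilizing gives a morphism from this stack to $\Mbar_0(Y)$. Let $\mM$ be the preimage of $\Mbar_0(Z,\gamma)$, which is open and closed by Lemma~\ref{lem:isolated}. Its fibre over $s\neq0$ is $\Mbar_0(Z,\gamma)$. Its fibre $\mM_0$ consists of all maps to expansions of $\yY_0$ whose degree over each $\widetilde C_v$ is $\gamma_v$.

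\begin{lem}\label{lem:proper}
The morphism $\mM\to\bA^1$ is proper.
\end{lem}
\begin{proof}
A point of $\mM_0$ gives a stable map to $\Tot_Z(N)$, that is, a pair $(u,\sigma)$. Let $K$ be a cluster with $\theta_p(\sigma(K))\neq0$. The part of the domain lying over $K$ maps to the fibre of the expanded $\yY_0$ over the point $\sigma(K)\in N|_p$. Since $w\neq0$ there, this fibre is a smooth conic together with chains of lines from the expansion. Predeformability forces the degree to be the same on all members of the chain, and equal to the total contact order at either end. So $K$ is balanced, and $\sigma$ is admissible. By rigidity $\sigma=0$.

Hence every map in $\mM$ lands in the preimage of the zero section $Z\times\bA^1\subset\nN$. This preimage is proper over $\bA^1$. The degrees on the $P_p$ are fixed by the contact orders with $D$. So the lemma follows from the properness theorem of \cite{Li1}.
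\end{proof}

It follows that $\GW_\gamma(Z)=\deg[\mM_0]^{\vir}$. Li's degeneration formula expresses this cycle as a sum over bipartite trees $T$. A vertex $a$ of $T$ is labelled by a moduli space $\Mbar_a$ of connected genus zero relative maps to one of the pieces in (\ref{fibre}). An edge $e$ matches two contact points of the same order $d_e$. With the contact points labelled by the edges, the term of $T$ is
\begin{align}\label{Li}
\frac{\prod_e d_e}{|\mathrm{Aut}\,T|}\ \Delta^!\prod_a[\Mbar_a]^{\vir},
\end{align}
where $\Delta$ is the product of the diagonals of $D$. We use the formula as an identity of cycles, for which the target need not be proper, and we apply it to a disconnected $D$. The cycle (\ref{Li}) lives on a fibre product which is finite over $\mM_0$, and hence proper.

Let $\bC^*$ scale the fibres of $N$. This action lifts to $P_p$, by scaling $X'$, and it is compatible with the gluing along $D$. So we can compute the degree of (\ref{Li}) by virtual localization \cite{GP}. Let $\sft$ be the equivariant parameter. Each $\Mbar_a$ has proper fixed locus and contributes its equivariant residue. Each edge contributes the equivariant Euler class $\sft^2$ of the plane. The product does not depend on $\sft$, and from now on we set $\sft=1$.

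\subsection{The contributions of the pieces}
We record residues in \emph{series with $k$ legs}
\begin{align*}
\mathsf F=\sum F(\mu^1,\ldots,\mu^k)\ p_{\mu^1}\otimes\cdots\otimes p_{\mu^k},
\end{align*}
where the partition $\mu^i$ lists the contact orders with the $i$-th boundary divisor. Given several such series and a matching of some of their legs, their \emph{tree contraction} is the sum over trees as in (\ref{Li}). That is, vertices carry terms of the series, an edge pairs two factors $p_d$ in matched legs and has weight $d$, and we divide by automorphisms.

For a rank two bundle $W$ of degree $a$ on $\bP^1$, relative to $k\geqslant1$ fibres, the residue is
\begin{align*}
V_{k,a}(\mu^1,\ldots,\mu^k)=\int_{[\Mbar_0(\bP^1,\mu^1,\ldots,\mu^k)]^{\vir}}\frac{1}{e(\mathbf R\pi_*u^*W\otimes\sft)} .
\end{align*}
It depends only on the class of $W$ in $K(\bP^1)$, hence only on $a$. Let $\sfV_{k,a}$ be the corresponding series.

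\begin{lem}\label{lem:vertex}
\begin{enumerate}
\item The coefficients of $\sfV_{k,0}$ are the Hurwitz numbers of connected genus zero covers of $\bP^1$ branched only over the $k$ given points.
\item We have $\sfV_{1,-1}=\sum_{d\geqslant1}\frac{(-1)^{d-1}}{d^2}p_d$.
\item If $k+k'\geqslant3$, the tree contraction of $\sfV_{k,a}$ and $\sfV_{k',a'}$ along one leg is $\sfV_{k+k'-2,a+a'}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), take $W$ trivial. The integrand is constant, so only spaces of virtual dimension zero contribute.

For (2), take $W=\oO(-1)\oplus\oO$. In degree $d$ the integrand is the total Chern class of the bundle $H^1(u^*\oO(-1))$, which has rank $d-1$. The virtual dimension is $d+\ell(\mu)-2$. So only $\mu=(d)$ contributes, and that integral equals $(-1)^{d-1}/d^2$ by \cite[Theorem 5.1]{BP1}; see also \cite[Proposition 5.2]{GPS}.

Part (3) is the degeneration formula for $\bP^1$, as in \cite{BP2}. Each contact point over the node of the target gives a factor $\sft^2=1$, by the normalization sequence.
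\end{proof}

\begin{lem}\label{lem:edge}
The series of the conic bundle $P_p$, relative to its two sections, is
\begin{align*}
\sfE=\sum_{d\geqslant1}\Big(\frac{(-1)^{d-1}}{d^2}\,(p_d\otimes1+1\otimes p_d)+\frac1d\,p_d\otimes p_d\Big).
\end{align*}
\end{lem}
\begin{proof}
The log canonical class of $P_p$ has degree zero on all compact curves. So a moduli space with $\ell$ contact points has virtual dimension $\ell$, and $\ell\geqslant1$. This space is proper over the plane $N|_p$, and we push its equivariant virtual class forward to the plane.

For $\ell\geqslant3$ we get zero. For $\ell=2$ we get a multiple of the fundamental class, which can be computed over $\{w\neq0\}$. There the only maps are the covers $z\mapsto z^d$ of the smooth conics, and each counts $1/d$. For $\ell=1$ the maps cover one of the two lines in a singular conic. Such a line meets $D$ once and has normal bundle $\oO(-1)\oplus\oO$, so Lemma~\ref{lem:vertex}~(2) applies.
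\end{proof}

We have proved the following.

\begin{prop}\label{prop:tree}
Place $\sfV_{k_v,k_v-2}$ at each vertex $v$ of $\Gamma$, with its terms of degree $d$ multiplied by $Q_v^d$, and place $\sfE$ on each edge. Then $\GW_\gamma(Z)$ is the coefficient of $Q^\gamma$ in their tree contraction.
\end{prop}

\section{Evaluation by Schur functions}

\subsection{Tree parts}
Put $q=e^{-\hbar}$. Let $F$ be a series with $k$ legs, with coefficients in $\bQ(\!(\hbar)\!)$ and constant term $1$. We call $F$ \emph{regular} if the coefficient of each $p_{\mu^1}\otimes\cdots\otimes p_{\mu^k}$ in $\log F$ lies in $\hbar^{\ell-2}\bQ[[\hbar]]$, where $\ell=\sum\ell(\mu^i)$. The coefficients of $\hbar^{\ell-2}$ then form the \emph{tree part} of $F$. We use the same terms when the variables $Q_v$ are present.

\begin{lem}\label{lem:wick}
Contract regular series along some of their legs by the Hall pairing, and assume that each coefficient of the result is a finite sum. Then the result is regular, and its tree part is the tree contraction of the tree parts.
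\end{lem}
\begin{proof}
By Wick's theorem, the logarithm of the contraction is a sum over connected graphs whose vertices carry terms of the logarithms. Consider a graph with $m$ vertices, $i$ edges and $\ell$ unpaired factors. Its order in $\hbar$ is at least
\begin{align*}
2i+\ell-2m=\ell-2+2b_1,
\end{align*}
where $b_1$ is its first Betti number. So the coefficient of $\hbar^{\ell-2}$ comes from trees, with the tree parts at the vertices.
\end{proof}

\subsection{The vertex}
Let $h(\square)$ denote hook lengths and let $\lambda'$ be the transpose of $\lambda$. Set
\begin{align*}
\varepsilon_\lambda=\prod_{\square\in\lambda}\frac{1}{h(\square)\,\hbar},\qquad
\kappa_\lambda=\sfs_{\lambda'}=q^{n(\lambda')}\prod_{\square\in\lambda}\frac{1}{1-q^{h(\square)}},\qquad
F_{k,a}=\sum_\lambda\varepsilon_\lambda^{\,2-k+a}\,\kappa_\lambda^{-a}\ s_\lambda^{\otimes k}.
\end{align*}
Schur functions are orthonormal, so contracting $F_{k,a}$ and $F_{k',a'}$ along one leg gives $F_{k+k'-2,a+a'}$.

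\begin{prop}\label{prop:vertex}
For $k\geqslant1$ and $a\geqslant-1$, the series $F_{k,a}$ is regular with tree part $\sfV_{k,a}$.
\end{prop}
\begin{proof}
By Frobenius' formula, $F_{k,0}$ is the generating series of possibly disconnected covers of $\bP^1$ branched over $k$ points, where a cover of degree $d$ has weight $\hbar^{d(k-2)}$. For a connected cover of genus $g$, the Riemann-Hurwitz formula gives $d(k-2)=2g-2+\ell$. This proves the case $a=0$.

By the dual Cauchy identity,
\begin{align}\label{cap}
F_{1,-1}=\sum_\lambda\sfs_{\lambda'}\,s_\lambda=\exp\sum_{d\geqslant1}\frac{(-1)^{d-1}}{d\,(1-q^d)}\,p_d .
\end{align}
This is regular with tree part $\sfV_{1,-1}$. Contracting it with $F_{k+1,0}$ gives the case $a=-1$ for all $k$, by Lemmas \ref{lem:vertex} and \ref{lem:wick}.

To reach $a>0$ we invert the operator $\Phi$ of contraction with $F_{2,-1}$, which is given by
\begin{align*}
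\Phi(s_\lambda)=(\kappa_\lambda/\varepsilon_\lambda)\,s_\lambda .
\end{align*}
Let $L_d$ be the $\bQ[[\hbar]]$-span of the elements $\hbar^{\ell(\mu)}p_\mu$ with $|\mu|=d$. We claim that $\Phi$ is an automorphism of $L_d$. The coefficient of $p_\mu\otimes p_\rho$ in $F_{2,-1}$ is a sum of products of $c$ coefficients of $\log F_{2,-1}$, where $c\leqslant\ell(\mu)$. So its order in $\hbar$ is at least
\begin{align*}
\ell(\mu)+\ell(\rho)-2c\ \geqslant\ \ell(\rho)-\ell(\mu).
\end{align*}
Hence $\Phi(L_d)\subset L_d$. The determinant of $\Phi$ on $L_d$ is $\prod_{|\lambda|=d}\kappa_\lambda/\varepsilon_\lambda$, which is $1$ modulo $\hbar$. This proves the claim.

Assume the proposition for $a-1$. Write $\log F_{k,a}=\sum_{d\geqslant1}G_d$, where $G_d$ has degree $d$ in each leg, and let $\Phi$ act on the first leg. Since $\Phi F_{k,a}=F_{k,a-1}$, we have
\begin{align}\label{recursion}
\Phi(G_d)=\big[\log F_{k,a-1}\big]_d-\Big[\log\Phi\exp\sum_{d'<d}G_{d'}\Big]_d ,
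\end{align}
where $[\ ]_d$ denotes the part of degree $d$. By induction on $d$ and Lemma~\ref{lem:wick}, the right hand side lies in $\hbar^{-2}L_d^{\otimes k}$. By the claim, so does $G_d$. Thus $F_{k,a}$ is regular.

Now multiply (\ref{recursion}) by $\hbar^2$ and reduce modulo $\hbar L_d^{\otimes k}$. The resulting equations say that the tree contraction of $\sfV_{2,-1}$ with the tree part of $F_{k,a}$ is $\sfV_{k,a-1}$. They have a unique solution, since $\Phi$ is invertible on $L_d/\hbar L_d$. By Lemma~\ref{lem:vertex}~(3), that solution is $\sfV_{k,a}$.
\end{proof}

\subsection{Proof of the formula}

\begin{thm}\label{thm:main}
The limit in (\ref{intro:N}) exists. If $Z\subset Y$ is rigid in degree $\gamma$, then
\begin{align*}
\GW_\gamma(Z)=N_\gamma(\Gamma).
\end{align*}
In particular, if $Z$ is rigid then its local GV invariants are the numbers $n_\gamma(\Gamma)$.
\end{thm}
\begin{proof}
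If $\Gamma$ has no edges, the Cauchy identity gives
\begin{align*}
\log\zZ_\Gamma=\sum_{d\geqslant 1}\frac{Q^d}{d(1-q^d)^2}.
\end{align*}
Rigidity forces $N\cong\oO(-1)^{\oplus2}$, and the theorem is the Aspinwall-Morrison formula.

Otherwise, consider the series with two legs
\begin{align*}
F_{\mathrm{edge}}=(F_{1,-1}\otimes F_{1,-1})\cdot\sum_\eta s_\eta\otimes s_\eta .
\end{align*}
Its last factor is $\exp\sum_d\frac1dp_d\otimes p_d$. So by (\ref{cap}) it is regular with tree part $\sfE$. Also $F_{1,-1}\cdot s_\eta=\sum_\lambda\sfs_{\lambda'/\eta'}\,s_\lambda$, and hence
\begin{align*}
F_{\mathrm{edge}}=\sum_{\lambda,\mu}\Big(\sum_\eta\sfs_{\lambda'/\eta}\,\sfs_{\mu'/\eta}\Big)s_\lambda\otimes s_\mu .
\end{align*}
On the other hand,
\begin{align*}
F_{k,k-2}=\sum_\lambda\sfs_{\lambda'}^{\,2-k}\,s_\lambda^{\otimes k}.
\end{align*}
Place $F_{k_v,k_v-2}$, weighted by $Q_v^{|\lambda|}$, at each vertex of $\Gamma$, and place $F_{\mathrm{edge}}$ on each edge. After transposing all partitions, their contraction is $\zZ_\Gamma$. By Proposition~\ref{prop:vertex} and Lemma~\ref{lem:wick}, the limit of $\hbar^2\log\zZ_\Gamma$ exists and equals the tree contraction in Proposition~\ref{prop:tree}.
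\end{proof}

\begin{rmk}\label{rmk:cover}
The number $n_\gamma(\Gamma)$ depends only on the subgraph supporting $\gamma$, as one sees by setting $Q_v=0$ in (\ref{intro:Z}). Each tree in Proposition~\ref{prop:tree} lifts to the universal cover $\widetilde\Gamma$, and $\pi_1(\Gamma)$ acts freely on the nonzero cycles with finite support in $\widetilde\Gamma$. Therefore
\begin{align*}
n_\gamma(\Gamma)=\sum_{\widetilde\gamma}n_{\widetilde\gamma}(\widetilde\Gamma),
\end{align*}
where $\widetilde\gamma$ runs over the connected lifts of $\gamma$, up to deck transformations. If $\widetilde\gamma$ is reduced, then a single tree contributes and $n_{\widetilde\gamma}(\widetilde\Gamma)=1$.
\end{rmk}

\section{Examples}

\subsection{The quintic 3-fold}

\begin{thm}\label{thm:quintic}
On a very general quintic 3-fold, every irreducible six-nodal plane section $Z$ is rigid. Hence its local GV invariant of degree $d$ is $n_d(6)$.
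\end{thm}
\begin{proof}
Consider the pairs $(Y,Z)$ with $Y$ a smooth quintic and $Z$ such a plane section. They form an irreducible variety of dimension $6+14+105=125$, which is the dimension of the space of quintics. By Lemma~\ref{lem:open}, it suffices to find for each $d$ one pair that is rigid in degree $d$.

Fix $Z=\{f=x_3=x_4=0\}$ and write $Y=\{f+x_3A+x_4B=0\}$. Then
\begin{align*}
N=\oO_Z(1)^{\oplus2},\qquad\theta_p=(A(p),B(p)).
\end{align*}
The six nodes impose independent conditions on quartics. So it is enough to show that $(\oO_Z(1)^{\oplus2},\theta)$ is rigid in degree $d$ for general $\theta\in(\bP^1)^6$.

For $d=1$, take $\theta_p=(1,0)$ at three nodes and $\theta_p=(0,1)$ at the other three. An admissible section is a pair of binary quintics, each with six prescribed zeros. So it vanishes.

For arbitrary $d$ we degenerate to Proposition~\ref{prop:model}. Two lines with no common point on $Z$ give an exact sequence
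\begin{align}\label{pencil}
0\to\oO_Z\to N\to\oO_Z(2)=\omega_Z\to0 .
\end{align}
Cover $Z$ by two affine open sets, of which $U_0$ contains all the nodes and $U_1$ contains none. Split (\ref{pencil}) over each of them, and write local sections as $(w,t)\in\omega_Z\oplus\oO_Z$. Consider the family
\begin{align*}
\theta_p^\epsilon=w+\epsilon\, b_p\,t ,
\end{align*}
where the $b_p\in\omega_Z|_p$ are general. Its general member is rigid in degree one.

Change the splitting over $U_0$, polynomially in $\epsilon$, so that $\theta^\epsilon_p=w$. The transition matrix becomes
\begin{align*}
\begin{pmatrix}g_{11}&g_{12}\\ g_{21}&g_{22}\end{pmatrix},\qquad
g_{11}\equiv g_{22}\equiv1,\quad g_{12}\equiv0\pmod\epsilon,
\end{align*}
where $g_{12}$ takes values in $\omega_Z$. Suppose $g_{12}=\epsilon^m\xi+O(\epsilon^{m+1})$. Then $\xi$ defines a class in $H^1(Z,\nu_*\omega_{\widetilde Z})=\bC$. If this class is zero, we can increase $m$ by upper triangular changes of the two splittings which are the identity at the nodes.

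This cannot be repeated forever. Otherwise we would obtain, over $\bC[[\epsilon]]$, a line subbundle of $N$ of degree zero on which every $\theta^\epsilon_p$ vanishes. Its pullback to $\widetilde Z$ would be trivial, contradicting the rigidity of the generic member in degree one. So after finitely many steps the class of $\xi$ is nonzero.

Now rescale $w$ by $\epsilon^{-m}$. For $\epsilon\neq0$ this does not change the normal datum. It replaces $(g_{12},g_{21})$ by $(\epsilon^{-m}g_{12},\epsilon^mg_{21})$, so the new family has transition matrix
\begin{align*}
\begin{pmatrix}1&\xi\\0&1\end{pmatrix}
\end{align*}
at $\epsilon=0$. This is the datum of Proposition~\ref{prop:model} with $c\neq0$, which is rigid. By Lemma~\ref{lem:open}, $(N,\theta^\epsilon)$ is rigid in degree $d$ for general $\epsilon$.
\end{proof}

\subsection{Star-shaped graphs}
Let $\Gamma$ have a central vertex $0$ and $k$ legs, and let the $i$-th leg have vertices $(i,1),\ldots,(i,r_i)$. Given $\gamma$ with $\gamma_0=r>0$, put $\gamma_{i,0}=r$ and $\gamma_{i,r_i+1}=0$, and define
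\begin{align*}
\mu^i_j=\gamma_{i,j-1}-\gamma_{i,j}\qquad(1\leqslant j\leqslant r_i+1).
\end{align*}
If all $\mu^i_j\geqslant0$, choose generic semisimple conjugacy classes $\mathsf C_1,\ldots,\mathsf C_k\subset\mathrm{GL}_r$, in the sense of \cite{HLRV}, whose eigenvalues have multiplicities $\mu^1,\ldots,\mu^k$. Let
\begin{align*}
M_\gamma=\{(A_i)\in\textstyle\prod_i\mathsf C_i\ :\ A_1\cdots A_k=1\}/\!\!/\mathrm{GL}_r .
\end{align*}
If some $\mu^i_j<0$, let $M_\gamma$ be empty.

\begin{prop}\label{prop:star}
We have $n_\gamma(\Gamma)=\chi(M_\gamma)$.
\end{prop}
\begin{proof}
Write $q^\bullet=(1,q,q^2,\ldots)$. For any set of variables $z$, the skew Cauchy identity gives
\begin{align*}
\sum_{\rho,\eta}\sfs_{\lambda/\eta}\,\sfs_{\rho/\eta}\,s_\rho(z)=s_\lambda(q^\bullet,z)\prod_{i}\prod_{j\geqslant0}(1-z_iq^j)^{-1}.
\end{align*}
Use this to sum along each leg, starting from its end. Up to a factor which does not involve $Q_0$, we obtain
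\begin{align}\label{HLRV}
\zZ_\Gamma=\sum_\lambda Q_0^{|\lambda|}\,\sfs_\lambda^{\,2-k}\prod_{i=1}^ks_\lambda(\mathbf x_i\,q^\bullet),
\qquad\mathbf x_i=(1,\ Q_{i,1},\ Q_{i,1}Q_{i,2},\ \ldots).
\end{align}
Let $\mathrm{Log}$ denote the plethystic logarithm of the right hand side of (\ref{HLRV}). Hausel, Letellier and Rodriguez-Villegas \cite[Theorem 1.2.3]{HLRV} proved that the coefficient of $Q_0^r\prod_i\mathbf x_i^{\mu^i}=Q^\gamma$ in $(1-q)^2\,\mathrm{Log}$ is a power of $q$ times the $E$-polynomial of $M_\gamma$. Its value at $q=1$ is $\chi(M_\gamma)$. Passing from $\mathrm{Log}$ to $\log$ introduces the factors
\begin{align*}
\lim_{q\to1}\frac{(1-q)^2}{j\,(1-q^j)^2}=\frac1{j^3},
\end{align*}
which are those in (\ref{intro:N}).
\end{proof}

By \cite{CB}, $M_\gamma$ is non-empty exactly when $\gamma$ is a root of $\Gamma$, and it is a point when $\gamma$ is a real root. For the null root of $\widetilde D_4$ it is a smooth cubic surface with a triangle of lines removed, so $n_\gamma(\Gamma)=6$. This is also the Euler number of the Kodaira fibre $I_0^*$.

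\subsection{Irreducible curves}
Let $\Gamma$ have one vertex and $g\geqslant1$ loops. Then $\widetilde\Gamma$ is the regular tree of valence $2g$. By \cite{FE}, the number of its subtrees with $d$ vertices, up to deck transformations, is
\begin{align*}
t_d(g)=\frac{2g}{d\,\big((2g-2)d+2\big)}\binom{(2g-1)d}{d-1}.
\end{align*}

\begin{prop}\label{prop:values}
We have $n_d(g)=t_d(g)$ for $d\leqslant4$, and
\begin{align*}
n_5(g)=t_5(g)+\binom{2g}{3},\qquad
n_6(g)=t_6(g)+3(2g-1)\binom{2g}{3}+6\binom{2g}{4}.
\end{align*}
\end{prop}
\begin{proof}
Apply Remark~\ref{rmk:cover}. The reduced lifts contribute $t_d(g)$. A non-reduced lift of degree at most six is supported on at most five vertices, so its support is star-shaped. By Proposition~\ref{prop:star} it contributes only if it is a root.

There are three such roots, and each has multiplicity two at the branch vertex and one elsewhere. They are supported on $D_4$, $D_5$ and $\widetilde D_4$, and their invariants are $1$, $1$ and $6$. Counting their positions in $\widetilde\Gamma$ gives the result.
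\end{proof}

For $g=6$ these are the values listed in the introduction. The value $n_2(6)=6$ agrees with Pandharipande's computation in \cite{CK}.

\begin{prop}\label{prop:growth}
If $Z\subset Y$ is rigid, then all $n_\gamma(\Gamma)$ are non-negative integers. For every $g\geqslant 1$ the numbers $n_d(g)$ are integers with $n_d(g)\geqslant t_d(g)$, and equality holds for $g=1$. In particular $n_d(1)=1$, and for $g\geqslant2$
\begin{align*}
\liminf_{d\to\infty}\,n_d(g)^{1/d}\geqslant\frac{(2g-1)^{2g-1}}{(2g-2)^{2g-2}} .
\end{align*}
\end{prop}
\begin{proof}
For $g=1$ the graph $\widetilde\Gamma$ is a chain, and all its roots are reduced. This gives $n_d(1)=t_d(1)=1$, in agreement with \cite{BKL}.

For the rest we use Pardon's generic transversality \cite{Par} in the following form. Given a cycle $\gamma$ on $Z$, an analytic neighbourhood of $Z$ has arbitrarily small complex deformations in which all cycles near $\gamma$ are supported on disjoint unions of smooth unobstructed curves. The rational ones among these have normal bundle $\oO(-1)^{\oplus2}$. By deformation invariance, used as in \cite{BKL}, and by (\ref{intro:AM}), the local GV invariant of class $\gamma$ is the number of smooth rational curves near $\gamma$. This proves the first assertion, and it uses rigidity only in the degrees $\gamma/k$.

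By Remark~\ref{rmk:cover}, it remains to realize each finite tree by a curve in a CY 3-fold which is rigid in finitely many given degrees. Let $(N,\theta)$ be a rigid datum on a nodal curve $Z$ with that dual graph. Embed $Z$ in $\bP^m$ by a sufficiently ample complete linear system, so that $N^\vee\otimes N_{Z/\bP^m}$ is sufficiently positive. Then $N$ embeds in $N_{Z/\bP^m}$ as a subbundle, in such a way that each $\theta_p$ is the restriction of the canonical quotient $N_{Z/\bP^m}|_p\to T^1_{Z,p}$. This subbundle defines a first order thickening of $Z$ of embedding dimension three.

Choose sections of a sufficiently positive twist of the ideal of this thickening. Together with a general vector bundle map, they give a determinantal 3-fold which contains the thickening and is smooth along $Z$. Its canonical class has degree zero on each component of $Z$, since $\det N\cong\omega_Z$. The proofs of Theorem~\ref{thm:main} and of the first assertion use nothing more about $K_Y$. So $n_{\widetilde\gamma}(\widetilde\Gamma)$ is a non-negative integer for every $\widetilde\gamma$, and the reduced lifts give the lower bound. The last statement follows from Stirling's formula.
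\end{proof}

\section{Calabi-Yau 4-folds}
The proof of Theorem~\ref{thm:main} also works with parameters. Let $X$ be a CY $n$-fold, and let $S\subset X$ be a closed subvariety of codimension two. Suppose that $S\to B$ is a projective equisingular family of connected nodal curves $Z_b$ with rational components, over a smooth connected base. Assume that the monodromy does not permute the components, so that $S=\bigcup_v S_v$.

Along its singular locus, $S$ is locally defined by $xy=t=0$. So $N_{S/X}$ induces a normal datum on each $Z_b$.

\begin{thm}\label{thm:family}
Suppose that these normal data are rigid in degree $\gamma$ for all $b\in B$. Then the stable maps of degree $\gamma$ to the fibres $Z_b$ form an open and closed subset of $\Mbar_0(X)$. The push-forward of its virtual class to $B$ is $N_\gamma(\Gamma)\cdot[B]$.
\end{thm}
\begin{proof}
The proof of Lemma~\ref{lem:isolated}, applied to $I_S$, shows that nearby maps lie in $S$. They have degree zero over $B$, so they lie in fibres.

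Construct $\yY$ from $S\subset X$ as in Section~\ref{sec:deg}. Its special fibre is a family over $B$ whose fibres are the varieties (\ref{fibre}). By the proof of Lemma~\ref{lem:proper}, the reduced moduli space $\mM_{\mathrm{red}}$ is proper over $B\times\bA^1$. Its virtual dimension is $n-2=\dim(B\times\bA^1)$. So the virtual class pushes forward to a multiple of $[B\times\bA^1]$, and we may compute this multiple over a point $(b,0)$.

The domains have $H^1(\oO_C)=0$. Hence the Gysin restriction of $[\mM_0]^{\vir}$ to $b$ is the virtual class for maps to the fibre of $\yY_0$ over $b$. Its degree is $N_\gamma(\Gamma)$, by the computation in Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:CY4}
Suppose that $X$ is a projective CY 4-fold and that all $Z_b$ are rigid. For $\alpha\in H^4(X)$, the contribution of $S$ to the Klemm-Pandharipande invariant is
\begin{align*}
n_{0,\gamma}(\alpha)=n_\gamma(\Gamma)\cdot\sum_v\gamma_v\int_{S_v}\alpha .
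\end{align*}
\end{cor}
\begin{proof}
Put $I(\gamma)=\sum_v\gamma_v\int_{S_v}\alpha$, which is linear in $\gamma$. By Theorem~\ref{thm:family}, the contribution of $S$ to the one-point GW invariant is
\begin{align*}
N_\gamma(\Gamma)\,I(\gamma)=\sum_{k|\gamma}\frac{1}{k^2}\,n_{\gamma/k}(\Gamma)\,I(\gamma/k).
\end{align*}
This is the relation which defines the invariants in \cite{KP}.
\end{proof}

\end{document}
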